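\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ind}{\operatorname{Ind}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Commuting flows and waists of locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that locally symmetric spaces of higher rank satisfy a linear waist inequality in every codimension up to the rank.

Let $G$ be a simple Lie group of real rank $r\geq2$, and let $M$ be any manifold of finite volume covered by its symmetric space. Then every continuous map $M\to\R^r$ has a fibre of volume at least $c(G)\vol(M)$. When $M$ is compact, its finite covers are also cosystolic expanders below the rank and topological expanders up to the rank. Property $(T)$ can be replaced by a uniform spectral gap for each simple factor.

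Both results come from a vanishing theorem for cohomology with finite coefficients over actions preserving an infinite measure. Its proof adapts the flow argument in the work of Machado and Yifrach on the Stuck--Zimmer conjecture.
\end{abstract}

\section{Introduction}

This paper shows that locally symmetric spaces of rank $r$ are $r$-dimensional expanders. The expansion is deduced from a vanishing theorem whose only analytic hypothesis is a spectral gap for each simple factor. We begin with its two geometric consequences.

\smallbreak

Throughout, $G$ is a connected semisimple linear Lie group without compact factors, of real rank $r\geq1$. Its symmetric space $X$ has dimension $n$, and $M_\Delta:=\Delta\backslash X$ for a torsion-free lattice $\Delta<G$. Call a unitary representation of $G$ \emph{gapped} if no simple factor of $G$ has almost invariant vectors in it. Call a family $\mathcal F$ of torsion-free lattices \emph{uniformly gapped} if $\bigoplus_{\Delta\in\mathcal F}L^2_0(G/\Delta)$ is gapped. If $G$ is simple and $r\geq2$, then by property $(T)$ the family of \emph{all} torsion-free lattices is uniformly gapped.

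\begin{theorem}[Waists up to the rank]\label{thm:waist}
Let $\mathcal F$ be a uniformly gapped family of lattices in $G$. There is $c>0$ such that, for every $\Delta\in\mathcal F$, every $1\leq\ell\leq r$ and every continuous map $f:M_\Delta\to\R^\ell$, some $y\in\R^\ell$ satisfies
\[
 \mathcal H^{n-\ell}\bigl(f^{-1}(y)\bigr)\geq c\,\vol(M_\Delta),
\]
where $\mathcal H^{n-\ell}$ is Hausdorff measure. In particular, if $G$ is simple and $r\geq2$, one constant works for all manifolds of finite volume covered by $X$.
\end{theorem}

The lattices here need not be cocompact or commensurable. For the covers of a fixed compact manifold we also obtain combinatorial expansion. We write $|b|$ for the number of simplices in the support of a cochain $b$.

\begin{theorem}[Cosystolic and topological expansion]\label{thm:expansion}
Let $\Gamma<G$ be a torsion-free cocompact lattice, let $\mathcal F$ be a uniformly gapped family of finite index subgroups of $\Gamma$, and let $A$ be a finite abelian group. Fix a smooth triangulation of $M_\Gamma$ and lift it to all covers. There is $c>0$ such that the following hold on $M_\Delta$ for every $\Delta\in\mathcal F$.
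\begin{enumerate}
\item[(i)] For $k\leq r-1$, every $A$-valued $k$-cocycle $z$ which is not a coboundary satisfies $|z|\geq c\,[\Gamma:\Delta]$.
\item[(ii)] For $k\leq r-2$ and every $A$-valued $k$-cochain $b$, there is a cocycle $z$ with $|db|\geq c\,|b-z|$.
\item[(iii)] For $1\leq\ell\leq r$ and every continuous map from the $\ell$-skeleton to $\R^\ell$, some point lies in the images of at least $c\,[\Gamma:\Delta]$ simplices of dimension $\ell$.
\end{enumerate}
\end{theorem}

\begin{remark}
By Clozel's theorem \cite{Clozel}, the torsion-free congruence subgroups of a simply connected, absolutely almost simple group over a number field form a uniformly gapped family. So both theorems also apply without property $(T)$, for instance to congruence covers of compact quaternionic Shimura varieties in $\SL_2(\R)^r$.
\end{remark}

\subsection{Historical background}
For $\ell=1$, a linear waist inequality is a form of the Cheeger inequality, and it follows from a spectral gap. Gromov \cite{Gr03,Gr10} developed the theory for higher $\ell$. He showed that large fibres are forced by filling inequalities with coefficients in $\Z/2$, and he asked for higher dimensional expanders of bounded geometry. Dotterrer, Kaufman and Wagner \cite{DKW} give a detailed account of his argument. Simplicial examples were found by Kaufman, Kazhdan and Lubotzky \cite{KKL} in dimension two, and by Evra and Kaufman \cite{EK} in all dimensions. They are skeleta of quotients of Bruhat--Tits buildings. The proofs use the expansion of links over a large residue field, which has no counterpart in a symmetric space.

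For manifolds, Bader and Sauer \cite{BSwaist} proved a uniform waist inequality with $\ell=2$ for the finite covers of a compact manifold whose fundamental group has property $(T)$. Fr\k{a}czyk and Lowe \cite{FL} used minimal submanifolds to treat $\ell=2$ for octonionic hyperbolic manifolds. For $\SL_m(\R)$ their method gives information on fibres when $\ell$ is at most about $m/8$. The expectation that higher expansion persists all the way to the rank belongs to the conjectural picture of below-rank phenomena drawn in \cite{BSsurvey}. We know of no earlier proof of Theorem~\ref{thm:waist} or Theorem~\ref{thm:expansion} in the full range for any $G$ of rank at least three.
\smallbreak

The corresponding linear theory is well developed. Vanishing below the rank was proved for bounded cohomology by Monod \cite{Monod}, for unitary coefficients by Bader and Sauer \cite{BShigher}, and for $L^p$-coefficients by Bader, Bader, Bader and Sauer \cite{BBBS}. Real fillings do not suffice for waists, because Gromov's argument ends by observing that a small constant is zero. Bader and Sauer \cite{BSwaist} pass from real to integral fillings by an integrality property special to cochains of degree one. We work with finite coefficients from the start.

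\subsection{Vanishing from a spectral gap in the factors}
Fix a finite abelian group $A$. For a measure space $(\Omega,m)$, let $V(\Omega)$ be the group of measurable functions $u:\Omega\to A$, modulo null sets, such that
\[
 |u|:=m\{\omega:u(\omega)\neq0\}<\infty.
\]
A cochain of very small support on a very large cover looks, after rescaling the measure, like a cochain with values in such a group. Both theorems therefore reduce to the following statement.

\begin{theorem}[Vanishing below the rank]\label{thm:vanishing}
Let $\Gamma<G$ be a torsion-free cocompact lattice, acting by measure preserving transformations on a standard $\sigma$-finite measure space $\Omega$. If $\Ind_\Gamma^G L^2(\Omega)$ is gapped, then
\[
 H^k(\Gamma,V(\Omega))=0\qquad\text{for all }k<r.
\]
\end{theorem}

The mechanism comes from Machado and Yifrach \cite{MY}. They consider an inequality which is measured along one factor of a product, and so is unchanged by a flow in the other factor. They run the flow for an arbitrarily long time, and on a space of infinite volume Howe--Moore makes one term of the inequality disappear. We apply this to a Levi subgroup, with a filling inequality in the role of their local spectral gap. Let $z$ be a cocycle of the semisimple part, and let $a$ be a central element fixing its class. The filling inequality gives primitives of $a^tz-z$ whose size does not depend on $t$, while $a^tz$ leaves every set of finite measure.

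With Banach coefficients one would now average over $t$. This is impossible in $V(\Omega)$, and the main new step is a substitute for it. The primitives converge in distribution to a primitive of $-z$ on an extension of $\Omega$. Vanishing in lower degrees then brings that primitive back down to $\Omega$. The outer structure of the proof follows the linear theory \cite{Monod,BShigher,BBBS}: an induction over subgroups attached to the Tits building, and a limit argument turning vanishing into an inequality.
\smallbreak

The range in Theorem~\ref{thm:vanishing} cannot be improved in general. For $q>r\geq2$, the standard cocompact arithmetic lattices $\Gamma<\mathrm{SO}^\circ(r,q)$ contain cocompact lattices $\Lambda$ of $\mathrm{SO}^\circ(r,q-1)$. Poincar\'e duality then gives $H^r(\Gamma,V(\Gamma/\Lambda))\cong H_{n-r}(\Lambda,A)\cong A$. We prove nothing about waists for $\ell>r$, and our constants are not effective.

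\subsection{Organisation of the paper}
Section~\ref{sec:vanishing} proves Theorem~\ref{thm:vanishing} by induction on the rank. The flow argument is Proposition~\ref{prop:flow}. Section~\ref{sec:main} feeds the resulting filling inequalities into Gromov's argument and deduces Theorems~\ref{thm:waist} and~\ref{thm:expansion}.

\section{The vanishing theorem}\label{sec:vanishing}

Let $R$ be a locally compact second countable group. An \emph{$R$-space} is a standard $\sigma$-finite measure space with a measure preserving Borel action of $R$. An \emph{extension} $\Omega'\to\Omega$ is an equivariant map sending the measure of $\Omega'$ to that of $\Omega$, so its fibres carry probability measures. The norm $|\cdot|$ makes $V(\Omega)$ a Polish group, on which $R$ acts continuously by isometries. If $Y$ is a probability space, we identify $V(Y\times\Omega)$ with the measurable maps $Y\to V(\Omega)$ of integrable norm.

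We define $H^k(R,V(\Omega))$ using equivariant Borel cochains $R^{k+1}\to V(\Omega)$ whose norm is bounded on compact sets. We call these cochains \emph{locally bounded}. For a countable discrete group this is ordinary cohomology.

For a torsion-free cocompact lattice $\Gamma<G$ there is also a simplicial model. Triangulate $M_\Gamma$ smoothly and lift the triangulation to $X$. Let $Z_k$ be the compact group of all $A$-valued simplicial $k$-cochains on $X$. Let $C^k(\Omega)$ be the group of $\Gamma$-equivariant measurable maps $b:\Omega\to Z_k$ with
\[
 |b|:=\sum_\sigma m\{\omega:b(\omega)(\sigma)\neq0\}<\infty,
\]
where $\sigma$ runs over representatives of the $\Gamma$-orbits of $k$-simplices. Put $C^{-1}(\Omega)=0$. Each $C^k(\Omega)$ is a finite sum of copies of $V(\Omega)$, and the coboundary $d$ is Lipschitz. Since $X$ is contractible, this complex computes $H^*(\Gamma,V(\Omega))$, naturally in the coefficients.
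\smallbreak

A $G$-space $\Omega$ is \emph{gapped} if $L^2(\Omega)$ is. A $\Gamma$-space $\Omega$ is \emph{gapped} if the induced $G$-space $(G\times\Omega)/\Gamma$ is, which is the hypothesis of Theorem~\ref{thm:vanishing}. A nonzero gapped space has infinite measure.

\begin{lemma}[Permanence of the gap]\label{lem:gap}
Let $\pi$ be a gapped representation of $G$.
\begin{enumerate}
\item[(a)] The tensor product of $\pi$ with any unitary representation is gapped.
\item[(b)] Let $L<G$ be connected and semisimple, with each simple factor noncompact and contained in a simple factor of $G$. Then $\pi|_L$ is gapped.
\item[(c)] The matrix coefficients of $\pi$ vanish at infinity.
\item[(d)] An extension of a gapped $G$-space or $\Gamma$-space is gapped.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a noncompact connected simple Lie group with finite center. If a representation of $S$ has no almost invariant vectors, then one of its tensor powers is weakly contained in the regular representation \cite{Cowling,Nevo}. This property survives tensor products and restriction to closed subgroups, and it excludes almost invariant vectors for nonamenable groups. This gives (a) and (b). Part (c) is the Howe--Moore theorem \cite{HM}.

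For (d), it suffices to treat $G$-spaces. If $F$ is an almost invariant unit vector on the extension, then its fibrewise $L^2$-norm is an almost invariant unit vector on the base.
\end{proof}

\subsection{From vanishing to a filling inequality}

Write $L_0^2(\Omega)$ for the orthogonal complement of the constants if $m(\Omega)<\infty$, and for all of $L^2(\Omega)$ otherwise. The next lemma will be used twice: on one space of infinite measure in the flow argument, and on families of probability spaces in Section~\ref{sec:main}.

\begin{lemma}[Filling inequality]\label{lem:filling}
Let $k\geq0$, and assume that $H^k(\Gamma,V(\Omega))=0$ for every gapped $\Gamma$-space $\Omega$. Let $\mathcal X$ be a family of $\Gamma$-spaces such that $\bigoplus_{\Omega\in\mathcal X}\Ind_\Gamma^GL^2_0(\Omega)$ is gapped. Then there is $\kappa\geq1$ with the following property. For every $\Omega\in\mathcal X$ and every $b\in C^k(\Omega)$ with $|b|\leq m(\Omega)/\kappa$, there is $\beta\in C^{k-1}(\Omega)$ such that
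\begin{equation}\label{eq:filling}
 |\beta|\leq\kappa|b|,\qquad |b-d\beta|\leq\kappa|db|.
\end{equation}
\end{lemma}

\begin{proof}
We claim that there is $N$ such that, whenever $0<|b|\leq m(\Omega)/N$ and $|db|\leq|b|/N$, some $\beta$ satisfies
\begin{equation}\label{eq:halving}
 |\beta|\leq N|b|,\qquad|b-d\beta|\leq|b|/2.
\end{equation}
If not, choose a counterexample $(\Omega_N,b_N)$ for each $N$, and rescale the measure so that $|b_N|=1$. Then $m(\Omega_N)\geq N$ and $|db_N|\leq1/N$.

The space $Z^*:=Z_k\setminus\{0\}$ is locally compact, and it is covered by the compact open sets $\{z:z(\sigma)\neq0\}$. The image of the measure of $\Omega_N$ under $b_N$ gives each of these sets mass at most $1$. Along a subsequence, these images converge on every compact open subset of $Z^*$ to a $\Gamma$-invariant Radon measure $\nu$. Put $\Omega_\infty:=(Z^*,\nu)$ and $b_\infty(z):=z$. Then $|b_\infty|=1$ and $db_\infty=0$.

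Let $\varphi$ be a locally constant complex function with compact support on $Z^*$, extended by $\varphi(0)=0$. The matrix coefficients of $\varphi\circ b_N$ converge to those of $\varphi$. The integrals of $\varphi\circ b_N$ stay bounded and $m(\Omega_N)\to\infty$, so the projections of these functions to the constants tend to zero in norm. Hence $L^2(\Omega_\infty)$ is weakly contained in $\bigoplus_NL_0^2(\Omega_N)$. Induction preserves weak containment \cite[Theorem~F.3.5]{BHV}, so $\Omega_\infty$ is gapped.

By assumption $b_\infty$ is a coboundary. Locally constant functions with compact support are dense in $V(\Omega_\infty)$. We can therefore find $\beta'\in C^{k-1}(\Omega_\infty)$, all of whose coordinates are such functions, with $|b_\infty-d\beta'|<1/2$. Extend it by $\beta'(0)=0$ and put $\beta_N:=\beta'\circ b_N$. Then
\[
 |\beta_N|\longrightarrow|\beta'|,\qquad |b_N-d\beta_N|\longrightarrow|b_\infty-d\beta'|.
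\]
So \eqref{eq:halving} holds for large $N$. This contradiction proves the claim.
\smallbreak

Now start from $b$ with $|b|\leq m(\Omega)/N$, and apply the claim for as long as possible. Each step halves the norm and leaves $db$ unchanged. If the process stops, the remaining cochain has norm at most $N|db|$. If it does not, the corrections form a convergent series whose sum has coboundary $b$. In both cases the total correction has norm at most $2N|b|$. So \eqref{eq:filling} holds with $\kappa=2N$.
\end{proof}

\subsection{Descent along extensions}

The primitives that we construct will live on extensions of the given space. The following lemma removes the extension. It is a form of \v Cech descent, and we apply it only when $R$ is countable or the extension is a product.

\begin{lemma}[Descent]\label{lem:descent}
Let $\Omega_0\to\Omega$ be an extension of $R$-spaces, and let $\Omega_p$ be the relative product of $p+1$ copies of $\Omega_0$ over $\Omega$. Assume that $H^j(R,V(\Omega_p))=0$ for all $j<k$ and $p\geq0$. Then the map
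\[
 H^k(R,V(\Omega))\longrightarrow H^k(R,V(\Omega_0))
\]
is injective.
\end{lemma}

\begin{proof}
Put $\Omega_{-1}:=\Omega$. Alternating sums of pullbacks give a complex of $R$-modules
\begin{equation}\label{eq:cech}
 0\longrightarrow V(\Omega)\overset{\delta}{\longrightarrow}V(\Omega_0)\overset{\delta}{\longrightarrow}V(\Omega_1)\overset{\delta}{\longrightarrow}\cdots,
\end{equation}
whose first map is injective. Choose a Borel map $e:\Omega\times[0,1]\to\Omega_0$ such that $e(\omega,\cdot)$ sends Lebesgue measure to the fibre measure over $\omega$. Let $p\geq0$ and $u\in V(\Omega_p)$ with $\delta u=0$. For $\omega_1,\dots,\omega_p$ above $\omega$, set
\[
 u_t(\omega_1,\dots,\omega_p):=u(e(\omega,t),\omega_1,\dots,\omega_p).
\]
By Fubini's theorem, $\int_0^1|u_t|\,dt=|u|$, and $\delta u_t=u$ for almost every $t$. Thus $u$ has a preimage of norm at most $|u|$, and \eqref{eq:cech} is exact.

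A continuous surjective homomorphism of Polish groups has a Borel section \cite[Theorem~12.17]{Kechris}. Take such a section of $\delta$, and correct it at each $u$ by the first suitable term of a dense sequence in the kernel. We obtain a Borel choice of preimage with norm less than $|u|+1$. An equivariant cochain can be prescribed freely on the tuples whose first entry is the identity. Hence \eqref{eq:cech} stays exact after taking locally bounded $j$-cochains of $R$, for each $j$.

Consequently $H^*(R,V(\Omega))$ is the cohomology of the total complex of locally bounded cochains with values in the $V(\Omega_p)$, $p\geq0$. Let $z$ be a $k$-cocycle with $\delta z=db_0$. Then $\delta b_0$ is a $(k-1)$-cocycle with values in $V(\Omega_1)$, so $\delta b_0=db_1$. Continuing in this way, we reach a $0$-cocycle $\delta b_{k-1}$, which is zero by assumption. With suitable signs, $(b_0,\dots,b_{k-1})$ is a primitive of $\delta z$ in the total complex.
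\end{proof}

To move between a group and a cocompact lattice we use the usual prism homotopy.

\begin{lemma}[Bounded displacement]\label{lem:prism}
Let $Y$ be an $R$-space of measure one. Let $\psi_y:R\to R$, $y\in Y$, be a Borel family of maps such that $\psi_{gy}(gg')=g\psi_y(g')$, and such that all the elements $g^{-1}\psi_y(g)$ lie in one compact set. For a locally bounded $k$-cocycle $z$ with values in $V(\Omega)$, put
\[
 z^\psi(g_0,\dots,g_k)(y):=z(\psi_y(g_0),\dots,\psi_y(g_k)).
\]
Then $z$ and $z^\psi$ have the same class in $H^k(R,V(Y\times\Omega))$.
\end{lemma}

\begin{proof}
Their difference is, up to sign, the coboundary of the locally bounded cochain
\[
 (g_0,\dots,g_{k-1})\longmapsto\Bigl(y\mapsto\sum_{i=0}^{k-1}(-1)^iz\bigl(g_0,\dots,g_i,\psi_y(g_i),\dots,\psi_y(g_{k-1})\bigr)\Bigr).\qedhere
\]
\end{proof}

\subsection{Gaining a degree from a commuting flow}

We come to the step modelled on \cite{MY}. Vanishing in degrees below $s$ yields information in degree $s$, as soon as there is a commuting transformation that escapes to infinity.

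\begin{proposition}[Invariant classes vanish]\label{prop:flow}
Let $L$ be a connected semisimple linear Lie group without compact factors, of real rank $s\geq1$, for which Theorem~\ref{thm:vanishing} holds. Let $\Lambda<L$ be a torsion-free cocompact lattice and let $\Omega$ be a gapped $\Lambda$-space. Let $a$ be a measure preserving automorphism of $\Omega$ which commutes with $\Lambda$, and assume that
\begin{equation}\label{eq:escape}
 m(a^tE\cap E')\underset{t\to\infty}{\longrightarrow}0\qquad\text{whenever }m(E),m(E')<\infty.
\end{equation}
Then $a$ fixes no nonzero class in $H^s(\Lambda,V(\Omega))$.
\end{proposition}

\begin{proof}
We use the simplicial model for $\Lambda$. Let $z\in C^s(\Omega)$ be a cocycle whose class is fixed by $a$. Since $a$ commutes with $\Lambda$ and preserves the measure, $|a^tz|=|z|$ for every integer $t$. So $a^tz-z$ is a coboundary of norm at most $2|z|$. Apply Lemma~\ref{lem:filling} in degree $s-1$ to the family $\{\Omega\}$. There is no restriction on the size of the cochain, because $m(\Omega)=\infty$. We obtain $b_t\in C^{s-1}(\Omega)$ with
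\begin{equation}\label{eq:primitives}
 db_t=a^tz-z,\qquad|b_t|\leq2\kappa|z|,
\end{equation}
where $\kappa$ is independent of $t$.
\smallbreak

The compact space $Z_{s-1}$ has countably many clopen subsets $U$. Pass to a sequence $t\to\infty$ along which each $\mathbf1_U\circ b_t$ converges weak-$*$ in $L^\infty(\Omega)$. The limits are almost everywhere finitely additive in $U$. By compactness they have the form $\omega\mapsto\nu_\omega(U)$, for a $\Lambda$-equivariant family of probability measures $\nu_\omega$ on $Z_{s-1}$. Thus
\[
 \Omega_0:=\Bigl(\Omega\times Z_{s-1},\ \int\delta_\omega\otimes\nu_\omega\,dm(\omega)\Bigr)
\]
is an extension of the $\Lambda$-space $\Omega$. Put $b(\omega,\zeta):=\zeta$. Testing on sets of finite measure that exhaust $\Omega$, we get $|b|\leq\liminf|b_t|$. By \eqref{eq:primitives} this is finite, so $b\in C^{s-1}(\Omega_0)$.

Let $\sigma$ be an $s$-simplex and let $E\subset\Omega$ have finite measure. The set of $(\omega,\zeta)$ with $\omega\in E$ and $d\zeta(\sigma)\neq-z(\omega)(\sigma)$ has measure
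\[
 \lim_t m\{\omega\in E:db_t(\omega)(\sigma)\neq-z(\omega)(\sigma)\}
 =\lim_t m\{\omega\in E:(a^tz)(\omega)(\sigma)\neq0\}.
\]
This is zero by \eqref{eq:escape}. Hence $db=-z$ on $\Omega_0$.
\smallbreak

All relative products of $\Omega_0$ over $\Omega$ are gapped, by Lemma~\ref{lem:gap}(d). Their cohomology vanishes in degrees below $s$, by Theorem~\ref{thm:vanishing} for $L$. Lemma~\ref{lem:descent} now shows that $z$ is a coboundary on $\Omega$.
\end{proof}

The center of a Levi subgroup supplies the required transformation.

\begin{corollary}[Levi subgroups]\label{cor:levi}
Assume that Theorem~\ref{thm:vanishing} holds for all groups of rank less than $r$. Let $\Omega$ be a gapped $G$-space. Let $R$ be a Levi subgroup of a proper parabolic subgroup of $G$, and let $j\geq1$ be the dimension of its split center. Then
\[
 H^q(R,V(\Omega))=0\qquad\text{for all }q\leq r-j.
\]
\end{corollary}

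\begin{proof}
Write $R={}^0R\times T$, where $T\cong\R^j$ is the split center. Let $L$ be the product of the noncompact simple factors of ${}^0R$. It is cocompact in ${}^0R$ and has real rank $s:=r-j$. By Borel's theorem \cite{Borel} and Selberg's lemma, $L$ has a torsion-free cocompact lattice $\Lambda$, which is trivial if $s=0$. Then $\Lambda':=\Lambda\times\Z^j$ is a cocompact lattice in $R$. Put $Y:=R/\Lambda'$, with its invariant probability measure, and let $\Omega'$ be any of the $R$-spaces $Y^p\times\Omega$ with $p\geq0$.

We first show that
\begin{equation}\label{eq:lattice-vanishing}
 H^q(\Lambda',V(\Omega'))=0\qquad\text{for }q\leq s.
\end{equation}
Take $a\neq1$ in $\Z^j$. By Lemma~\ref{lem:gap}(c), it satisfies \eqref{eq:escape} on $\Omega$, and hence on $\Omega'$. It therefore fixes no nonzero element of $V(\Omega')$, which proves \eqref{eq:lattice-vanishing} when $s=0$.

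Suppose that $s\geq1$. We have $\Ind_\Lambda^LL^2(\Omega')\cong L^2(L/\Lambda)\otimes L^2(Y^p)\otimes L^2(\Omega)$. So $\Omega'$ is a gapped $\Lambda$-space, by Lemma~\ref{lem:gap}(a) and (b), and $H^q(\Lambda,V(\Omega'))=0$ for $q<s$. The Hochschild--Serre spectral sequence gives \eqref{eq:lattice-vanishing} for $q<s$. It also gives
\[
 H^s(\Lambda',V(\Omega'))\cong H^s(\Lambda,V(\Omega'))^{\Z^j},
\]
and the right side is zero by Proposition~\ref{prop:flow}.
\smallbreak

We now prove by induction on $q\leq s$ that $H^q(R,V(\Omega'))=0$ for all these spaces $\Omega'$. The case $q=0$ follows from \eqref{eq:lattice-vanishing}. Let $z$ be a locally bounded $q$-cocycle of $R$ with $q\geq1$. By \eqref{eq:lattice-vanishing}, its restriction to $\Lambda'$ is $db$ for some cochain $b$ of $\Lambda'$.

A relatively compact fundamental domain gives a Borel map $\rho:R\to\Lambda'$ with $\rho(\lambda g)=\lambda\rho(g)$ and with $g^{-1}\rho(g)$ bounded. For $y=h\Lambda'\in Y$, put
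\begin{align*}
 \psi_y(g)&:=h\rho(h^{-1}g),\\
 b'(g_0,\dots,g_{q-1})(y)&:=h\cdot b\bigl(\rho(h^{-1}g_0),\dots,\rho(h^{-1}g_{q-1})\bigr).
\end{align*}
Neither expression depends on the representative $h$. Choosing $h$ in a compact set shows that $b'$ is locally bounded, and clearly $db'=z^\psi$. By Lemma~\ref{lem:prism}, the class of $z$ vanishes on $Y\times\Omega'$. The relative products of this extension are the spaces $Y^{i+1}\times\Omega'$, to which the induction hypothesis applies. Lemma~\ref{lem:descent} finishes the proof.
\end{proof}

\subsection{The opposition complex and the end of the proof}

Let $\mathcal O$ be the simplicial complex whose simplices are the ordered pairs of opposite proper parabolic subgroups of $G$. It has dimension $r-1$. By a theorem of von Heydebreck \cite{vH}, valid for every spherical building, it is $(r-2)$-connected.

The group $G$ acts on $\mathcal O$ with a single top dimensional simplex as strict fundamental domain. The faces of this simplex are indexed by the nonempty subsets $I\subset\{1,\dots,r\}$. The stabilizer $R_I$ of the face $I$ is a Levi subgroup whose split center has dimension $|I|$.

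\begin{lemma}[Forgetting the topology]\label{lem:abstract}
Assume that Theorem~\ref{thm:vanishing} holds for all groups of rank less than $r$, and let $\Omega$ be a gapped $G$-space. Then every locally bounded cocycle of $G$ of degree $k<r$ with values in $V(\Omega)$ is the coboundary of an equivariant cochain, not necessarily Borel.
\end{lemma}

\begin{proof}
Let $D^{p,q}$ be the direct sum, over $|I|=p+1$, of the groups of locally bounded $q$-cochains of $R_I$ with values in $V(\Omega)$. Alternating sums of restrictions make $D$ a double complex. By Corollary~\ref{cor:levi}, its $p$-th column has no cohomology in degrees $q\leq r-1-p$. So its total complex has no cohomology in degrees $k\leq r-1$. Given a cocycle $z$ as in the statement, the total cocycle $(z|_{R_{\{i\}}})_i\in D^{0,k}$ is therefore a coboundary.

Now regard all the groups as discrete, and write $F_q(R)=\Z[R^{q+1}]$ for the standard resolution. Let $P_\bullet$ be the total complex of
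\[
 \bigoplus_{|I|=p+1}\Z[G]\otimes_{\Z[R_I]}F_q(R_I).
\]
It is quasi-isomorphic to the chain complex of $\mathcal O$, so the augmented complex $P_\bullet\to\Z$ is exact in degrees at most $r-2$. Let $\iota:P_\bullet\to F_\bullet(G)$ be the chain map given by the inclusions for $p=0$ and by zero for $p>0$. The first paragraph shows that $z\circ\iota$ is a coboundary.

Since $F_\bullet(G)$ is free, exactness gives an equivariant chain map $\alpha:F_\bullet(G)\to P_\bullet$ over the identity of $\Z$, defined in degrees at most $r-1$. In those degrees $\iota\alpha$ is homotopic to the identity. Hence $z$ is cohomologous to the coboundary $z\circ\iota\circ\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
We argue by induction on $r$, and for fixed $r$ by induction on $k$, for all gapped $\Gamma$-spaces at once. A gapped space has no invariant set of finite positive measure, which settles $k=0$ and hence $r=1$.

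Let $1\leq k<r$, and let $z:\Gamma^{k+1}\to V(\Omega)$ be a cocycle. Let $\widehat\Omega$ be the induced $G$-space, whose points are the classes $[h,\omega]=[h\gamma^{-1},\gamma\omega]$. Choose a Borel map $\rho:G\to\Gamma$ with $\rho(\gamma g)=\gamma\rho(g)$ and with $g^{-1}\rho(g)$ bounded. Then
\[
 \widehat z(g_0,\dots,g_k)[h,\omega]:=z\bigl(\rho(h^{-1}g_0),\dots,\rho(h^{-1}g_k)\bigr)(\omega)
\]
is a locally bounded cocycle of $G$ with values in $V(\widehat\Omega)$. By Lemma~\ref{lem:abstract}, $\widehat z=d\widehat b$ for some equivariant cochain $\widehat b$. We only use its countably many values on $\Gamma^k$, so its lack of measurability is harmless.
\smallbreak

Let $\Gamma$ act on $Y:=\Gamma\backslash G$ by $\gamma\cdot\Gamma h=\Gamma h\gamma^{-1}$. For $y=\Gamma h$, put
\begin{align*}
 b(\gamma_0,\dots,\gamma_{k-1})(y,\omega)&:=\widehat b\bigl(\rho(h\gamma_0),\dots,\rho(h\gamma_{k-1})\bigr)[h,\omega],\\
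 \psi_y(\gamma)&:=\rho\bigl(h^{-1}\rho(h\gamma)\bigr).
\end{align*}
Both are independent of the representative $h$, and both are $\Gamma$-equivariant. Let $h$ range over a relatively compact fundamental domain. Then each value of $b$ involves finitely many values of $\widehat b$, and the map $(h,\omega)\mapsto[h,\omega]$ is locally measure preserving with bounded multiplicity. So $b$ takes values in $V(Y\times\Omega)$.

Writing $\rho(h\gamma)=h\gamma u$ with $u$ bounded gives $\gamma^{-1}\psi_y(\gamma)=\rho(u)$, which lies in a fixed finite set. The definition of $\widehat z$ gives $db=z^\psi$. By Lemma~\ref{lem:prism}, the class of $z$ vanishes on $Y\times\Omega$. The spaces $Y^{p+1}\times\Omega$ are gapped, so by induction they have no cohomology in degrees below $k$. Lemma~\ref{lem:descent} shows that $z$ is a coboundary.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

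Fix a torsion-free cocompact lattice $\Gamma<G$ and a smooth triangulation of $M_\Gamma$, with $N_0$ simplices in all. In Theorem~\ref{thm:expansion} these are given. In Theorem~\ref{thm:waist} we choose them arbitrarily, with no relation to $\mathcal F$.

To each $\Delta\in\mathcal F$ we attach a $\Gamma$-space $\Omega_\Delta$ of measure one. It is $\Gamma/\Delta$ for Theorem~\ref{thm:expansion}, and $G/\Delta$ for Theorem~\ref{thm:waist}. In the two cases we have, respectively,
\[
 \Ind_\Gamma^GL_0^2(\Omega_\Delta)\subset L_0^2(G/\Delta),\qquad
 \Ind_\Gamma^GL_0^2(\Omega_\Delta)\cong L^2(G/\Gamma)\otimes L_0^2(G/\Delta).
\]
By Lemma~\ref{lem:gap}(a) and Theorem~\ref{thm:vanishing}, Lemma~\ref{lem:filling} applies to the family $(\Omega_\Delta)$ in every degree $k<r$. Fix a constant $\kappa$ that works in all these degrees. In particular, for $k<r$,
\begin{equation}\label{eq:small-cocycles}
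 z\in C^k(\Omega_\Delta),\quad dz=0,\quad|z|\leq1/\kappa
 \quad\Longrightarrow\quad z=d\beta\ \text{ with }\ |\beta|\leq\kappa|z|.
\end{equation}

\subsection{Points covered by many simplices}

For $\omega=g\Delta\in\Omega_\Delta$, let $\phi_\omega:X\to M_\Delta$ be the covering map $x\mapsto\Delta g^{-1}x$. It satisfies $\phi_{\gamma\omega}(\gamma x)=\phi_\omega(x)$. The next proof is Gromov's argument \cite{Gr10,DKW}, carried out in $C^*(\Omega_\Delta)$ with $A=\Z/2$. We have no filling theorem for cocycles of degree $r$. To reach $\ell=r$, we fill the fibres one after another along a path.

\begin{proposition}[Overlap]\label{prop:overlap}
There is $c_0>0$ with the following property. For every $\Delta\in\mathcal F$, every $1\leq\ell\leq r$ and every continuous $f:M_\Delta\to\R^\ell$, there are $y\in\R^\ell$ and an $\ell$-simplex $\sigma$ of $X$ such that
\[
 m\{\omega\in\Omega_\Delta:y\in f(\phi_\omega(\sigma))\}\geq c_0.
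\]
\end{proposition}

\begin{proof}
After composing with a homeomorphism from $\R^\ell$ onto a ball, we may assume that $f$ is bounded. Put
\[
 \kappa_0:=\kappa,\qquad\kappa_i:=\kappa(1+2r\kappa_{i-1}),\qquad\eta:=\frac1{\kappa\kappa_r}.
\]Given $\varepsilon>0$, choose a smooth map $f_\varepsilon$ uniformly within $\varepsilon$ of $f$. Choose a cubical grid in $\R^\ell$ whose cells have diameter at most $\varepsilon$. By the theorems of Sard and Fubini, we can translate the grid so that, for almost every $\omega$, the restriction of $f_\varepsilon\circ\phi_\omega$ to every simplex is transverse to every cell. Let $Q$ be a cube, made of cells, whose interior contains the image of $f_\varepsilon$.

For an $i$-cell $\tau$ of $Q$, define $F(\tau)\in C^{\ell-i}(\Omega_\Delta)$ by
\[
 F(\tau)(\omega)(\sigma):=\#\{x\in\sigma:f_\varepsilon(\phi_\omega(x))\in\tau\}\pmod 2,
\]
and extend $F$ linearly to chains. When $\dim\sigma+\dim\tau=\ell+1$, the set on the right is a compact $1$-manifold. Counting its boundary points gives $dF(\tau)=F(\partial\tau)$. Also $F(\tau)=0$ for $\tau\subset\partial Q$. Almost surely, the image of each vertex lies in exactly one $\ell$-cell. So $\sum_{\dim\tau=\ell}F(\tau)$ is the constant $0$-cochain $1$.
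\smallbreak

We claim that $|F(\tau)|>\eta$ for some cell $\tau$. Suppose not. For the cells $\tau$ of $Q$ of dimension $i=0,\dots,\ell$, we construct $B(\tau)\in C^{\ell-i-1}(\Omega_\Delta)$ such that
\begin{equation}\label{eq:homotopy}
 dB(\tau)=F(\tau)+B(\partial\tau),\qquad|B(\tau)|\leq\kappa_i\eta,
\end{equation}
with $B(\tau)=0$ for $\tau\subset\partial Q$.

Begin with the vertices, moving inwards from $\partial Q$ along edges. Suppose that $B(v)$ has been defined and that an edge $e$ joins $v$ to a new vertex $v'$. The cochain $b:=B(v)+F(e)$ has degree $\ell-1<r$, and
\[
 db=F(v'),\qquad|b|\leq(\kappa+1)\eta\leq1/\kappa.
\]
By \eqref{eq:filling}, we can add a coboundary to $b$ to obtain $B(v')$ with $|B(v')|\leq\kappa|F(v')|\leq\kappa\eta$. Thus the bound does not deteriorate along the path.

Now let $\tau\not\subset\partial Q$ have dimension $i\geq1$, and suppose that $B$ has been defined in lower dimensions. Then $z:=F(\tau)+B(\partial\tau)$ is a cocycle of degree $\ell-i<r$, and
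\[
 |z|\leq(1+2r\kappa_{i-1})\eta\leq1/\kappa.
\]
So \eqref{eq:small-cocycles} provides $B(\tau)$.

For $i=\ell$ we have $B(\tau)\in C^{-1}=0$, and \eqref{eq:homotopy} says that $F(\tau)=B(\partial\tau)$. Summing over the $\ell$-cells gives $1=B(\partial Q)=0$. This proves the claim.
\smallbreak

Take a cell $\tau$ with $|F(\tau)|>\eta$ and a point $y_\varepsilon\in\tau$. One of the finitely many orbit representatives $\sigma$ of dimension at most $\ell$ satisfies
\[
 m\{\omega:\operatorname{dist}(y_\varepsilon,f(\phi_\omega(\sigma)))\leq2\varepsilon\}\geq\eta/N_0.
\]
The points $y_\varepsilon$ stay bounded. Let $\varepsilon\to0$ along a sequence for which $\sigma$ is constant and $y_\varepsilon\to y$. Each $f(\phi_\omega(\sigma))$ is compact, so the reverse Fatou lemma gives the required bound with $c_0=\eta/N_0$. Finally, replace $\sigma$ by an $\ell$-simplex containing it.
\end{proof}

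\subsection{Expansion of finite covers}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
Put $N:=[\Gamma:\Delta]$. The complex $C^*(\Gamma/\Delta)$ is the simplicial cochain complex of $M_\Delta$, and its norm is the size of the support divided by $N$. In this proof $|\cdot|$ denotes the size of the support, as in the statement.

By \eqref{eq:small-cocycles}, a cocycle $z$ of degree $k<r$ with $|z|\leq N/\kappa$ is a coboundary. This gives (i).

For (ii), let $b$ have degree $k\leq r-2$. If $|db|\leq N/\kappa$, then \eqref{eq:small-cocycles} applied to $db$ gives $\beta$ with $d\beta=db$ and $|\beta|\leq\kappa|db|$. We take $z:=b-\beta$. Otherwise $|b|\leq N_0N\leq N_0\kappa|db|$, and we take $z:=0$.

For (iii), extend the map continuously to $M_\Delta$ and apply Proposition~\ref{prop:overlap}. As $\omega$ ranges over $\Gamma/\Delta$, the sets $\phi_\omega(\sigma)$ are $N$ distinct $\ell$-simplices of $M_\Delta$. The images of at least $c_0N$ of them contain $y$.
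\end{proof}

\subsection{The waist inequality}

Here $\Omega_\Delta=G/\Delta$, so that $\phi_\omega(\sigma)$ is a randomly placed copy of the simplex $\sigma$. Such a simplex is unlikely to meet a set of small $(n-\ell)$-dimensional measure.

\begin{proof}[Proof of Theorem~\ref{thm:waist}]
Let $y$ and $\sigma$ be given by Proposition~\ref{prop:overlap}. Below, $C$ denotes constants depending only on $X$ and on the fixed triangulation of $M_\Gamma$.

Let $U\subset M_\Delta$ be a ball of radius $t\leq1$. The smooth simplex $\sigma$ is covered by at most $Ct^{-\ell}$ balls of radius $t$, with centers $x_j$. Each $\phi_\omega$ is $1$-Lipschitz. So if $\phi_\omega(\sigma)$ meets $U$, then some $\phi_\omega(x_j)$ lies in the concentric ball of radius $2t$. That ball has volume at most $Ct^n$, and each point $\phi_\omega(x_j)$ is uniformly distributed in $M_\Delta$. Therefore
\[
 m\{\omega:\phi_\omega(\sigma)\cap U\neq\emptyset\}\leq\frac{Ct^{n-\ell}}{\vol(M_\Delta)}.
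\]
Sum this over a countable cover of $f^{-1}(y)$ by small balls, and take the infimum over such covers. We obtain
\[
 c_0\leq m\{\omega:\phi_\omega(\sigma)\cap f^{-1}(y)\neq\emptyset\}
 \leq C\,\frac{\mathcal H^{n-\ell}(f^{-1}(y))}{\vol(M_\Delta)}.
\]
Neither $c_0$ nor $C$ depends on $\Delta$ or on $f$.
\end{proof}

\end{document}
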